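# Phase coexistence in the Falicov–Kimball model using determinantal point processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ions of the Falicov–Kimball model form a Gibbs point process whose interaction is produced by a sea of free electrons. Freericks, Lieb and Ueltschi (2002) proved that ions and electrons segregate in the ground state when their repulsion is strong. Whether segregation produces a phase transition at positive temperature was left open. We prove that it does, in every dimension $d\ge2$. At low temperature, the intensity of the ions jumps from almost 0 to almost 1 at a critical activity. This holds at every electron density if the repulsion is strong, and for every positive repulsion if the electron density is low. The proof replaces the electrons by a determinantal point process whose kernel is patched together from several configurations. It also yields ferromagnetism at positive temperature in the Kondo lattice with Ising spins.

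## 1. Introduction

The Falicov–Kimball model is a basic model of correlated electrons (Falicov and Kimball, 1969; Kennedy and Lieb, 1986). It is the Hubbard model in which one of the two species, called ions, cannot hop. Once the electrons are integrated out, the ions form a point process on the lattice. On a finite torus its density is

$$f(w)\propto z^{|w|}\det\big(I+e^{-\beta(T-\mu+Uw)}\big).$$

Here $w$ is the indicator of the sites occupied by ions, $|w|$ is their number and $z>0$ their activity. The matrix $T$ is the positive lattice Laplacian, $\beta$ is the inverse temperature, $\mu$ is the chemical potential of the electrons and $U>0$ is the repulsion between the two species.

Long-range order at positive temperature is known for insulating phases. Kennedy and Lieb (1986) obtained the chessboard phase at half filling, and Datta, Fernández and Fröhlich (1999) treated further periodic phases. Away from half filling, Freericks and Falicov (1990) conjectured that the two species segregate: the ions pack together and leave the remaining sites to the electrons. For ground states and large $U$, this was proved by Lemberger (1992) in dimension one and by Freericks, Lieb and Ueltschi (2002) in all dimensions.

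At positive temperature, segregation should give a first-order transition. One is found in the limit of infinite dimension (Freericks, Gruber and Macris, 1999). The estimates of Freericks, Lieb and Ueltschi show that interfaces are sparse at low temperature, but this is equally true in dimension one and does not imply a transition. To our knowledge, the problem has remained open in every finite dimension $d\ge 2$.

The difficulty is that the phase without ions is a metal. The interaction that it induces oscillates and decays slowly up to distances of order $\beta$. The effect of removing a contour therefore depends on distant ions. The theory of Pirogov and Sinai (1975) and Zahradník (1984) does not cover this situation, nor do recent extensions such as Cannon, Helmuth and Perkins (2024) or Dereudre and Renaud-Chan (2026).

Our method resembles an idea of Coeurjolly and Lavancier (2017). To approximate the intensity of a Gibbs point process, they replace the intractable law by a determinantal point process (DPP) of their choice, and compute with kernels of the form $\sqrt{1-g}\,K\sqrt{1-g}$. We make such a substitution inside a variational formula, so that it gives a rigorous bound. The electrons are replaced by the DPP with kernel

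$$\sum_j\chi_jK_j\chi_j,\qquad \sum_j\chi_j^2=1,$$

where $K_j$ is the electron kernel of a configuration that agrees with $w$ on the support of $\chi_j$. The error depends only on the gradients of the $\chi_j$, and not on the temperature. Pieces of different configurations can then be glued at a cost far below that of an interface.

The outcome is the following. For each $\mu\in(0,4d)$ there is a finite threshold $U_0(\mu)$, with $U_0(\mu)\le C\sqrt\mu$ for small $\mu$. If $U\ge U_0(\mu)$, $\eta>0$ and $\beta$ is large, there is an activity $z_c$ at which the left and right intensities of the ions satisfy

$$\lambda_-(z_c)\le\eta,\qquad \lambda_+(z_c)\ge1-\eta .$$

In particular every $U>0$ is covered at low electron density. In that regime the result appears to be new for $d\ge 2$ even at zero temperature.

Section 2 introduces the model and the facts on DPPs that we need. Section 3 gives two approximations of the energy. Section 4 derives the phase transition from them and treats the Kondo lattice.

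## 2. The Falicov–Kimball model and determinantal point processes

### 2.1. Background and notation

Let $d\ge2$ and $\mathbb T=(\mathbb Z/M\mathbb Z)^d$ with $M\ge3$. A configuration is a function $w:\mathbb T\to\{0,1\}$. The two constant configurations are written $0$ and $1$. For $V\subset\mathbb T$ and $t\in\{0,1\}$, we write $w_V^t$ for the configuration equal to $w$ on $V$ and to $t$ elsewhere.

A nearest-neighbour edge is *broken* if $w$ takes different values at its ends. Let $P(w;B)$ be the number of broken edges with both ends in $B$, and $P(w)=P(w;\mathbb T)$. For a function $\chi$ on $\mathbb T$, put

$$\mathcal E(\chi)=\sum_{\text{edges }\{x,y\}}(\chi(x)-\chi(y))^2 .$$

Functions on $\mathbb T$ are identified with diagonal matrices. The Hilbert–Schmidt norm is $\|\cdot\|$, and $\operatorname{dist}$ is the sup-distance. Constants $C,c>0$ depend only on $d$ and may change from line to line.

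We use three classical facts.

* **(F1)** Under a translation-invariant law on configurations, the entropy of the restriction to $V$ is at least $|V|/|\mathbb T|$ times the total entropy. This is Shearer's inequality (Chung et al., 1986) applied to the translates of $V$.
* **(F2)** A set of $m$ sites that fills at most half of a cube of $\mathbb Z^d$ is joined to the rest of the cube by at least $m^{1-1/d}$ edges (Bollobás and Leader, 1991).
* **(F3)** Call two points of $\mathbb Z^d$ adjacent if their sup-distance is one. If $\Gamma$ is connected and $Y$ is a component of its complement, the points of $Y$ adjacent to $\Gamma$ form a connected set (Timár, 2013). At most $C^k$ connected sets of $k$ points contain or surround a given point (Friedli and Velenik, 2017).

### 2.2. The Falicov–Kimball model

The Laplacian is $(T\psi)(x)=\sum_{y\sim x}(\psi(x)-\psi(y))$. Its symbol is $\varepsilon(k)=\sum_{j=1}^d(2-2\cos k_j)\in[0,4d]$. Put $A_w=T-\mu+Uw$. The pressure

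$$p(z)=\lim_{M\to\infty}\frac1{|\mathbb T|}\log\sum_wz^{|w|}\det(I+e^{-\beta A_w})$$

exists and is convex in $\log z$ (Israel, 1979). Its left and right derivatives in $\log z$ are the intensities $\lambda_-(z)$ and $\lambda_+(z)$. A first-order transition occurs when they differ.

Let $F(\xi)=-\beta^{-1}\log(1+e^{-\beta\xi})$, which is a concave function. For a constant configuration $t$, the number $f_t=F(A_t)(x,x)$ does not depend on $x$. Define the local and total energies

$$e_x(w)=F(A_w)(x,x)-f_{w(x)},\qquad H(w)=\sum_xe_x(w),$$

and write $e(\varphi,w)=\sum_x\varphi(x)e_x(w)$. The family $e_x$ is translation covariant and vanishes on constant configurations. Moreover

$$z^{|w|}\det(I+e^{-\beta A_w})=e^{-\beta f_0|\mathbb T|}\,e^{-\beta H(w)+h|w|},\qquad h=\log z-\beta(f_1-f_0).\tag{2.1}$$

### 2.3. Determinantal point processes

A symmetric matrix $K$ with $0\le K\le I$ is the kernel of a DPP on $\mathbb T$. This process contains a set $B$ with probability $\det(K(x,y))_{x,y\in B}$. For $0\le\chi\le1$, the kernel $\chi K\chi$ describes its independent thinning with retention probability $\chi^2$. This is the kernel that Coeurjolly and Lavancier use, with $\chi^2=1-g$.

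Given the ions, the electrons form the DPP with kernel $K_w=(I+e^{\beta A_w})^{-1}$. The next statement is the classical variational principle for free fermions. It gives the direction of the error made when another DPP is substituted for this one. Let $\operatorname{ent}(r)=-r\log r-(1-r)\log(1-r)$.

**Proposition 2.1.** *We have $F(A_w)=A_wK_w-\beta^{-1}\operatorname{ent}(K_w)$. For every kernel $K$,*

$$\operatorname{Tr}F(A_w)\le\operatorname{Tr}(A_wK)-\beta^{-1}\operatorname{Tr}\operatorname{ent}(K).$$

*Proof.* For $\xi\in\mathbb R$ and $r\in[0,1]$ we have $F(\xi)\le\xi r-\beta^{-1}\operatorname{ent}(r)$, with equality at $r=(1+e^{\beta\xi})^{-1}$. The equality gives the first claim. If $\psi$ is a unit eigenvector of $K$ with eigenvalue $r$, concavity gives

$$\langle\psi,F(A_w)\psi\rangle\le F(\langle\psi,A_w\psi\rangle)\le r\langle\psi,A_w\psi\rangle-\beta^{-1}\operatorname{ent}(r).$$

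Sum over an eigenbasis of $K$. ∎

## 3. Energy approximation

### 3.1. Surface approximation

The energy is bounded below by the size of the interface. For large $U$ this is the main estimate of Freericks, Lieb and Ueltschi (2002), who refined the inequality of Berezin (1972) and Li and Yau (1983). The proof below starts from the same inequality and also reaches small $U$.

**Proposition 3.1.** *Let $0<\mu<4d$. There are positive constants $a,U_0,\beta_1,M_0$, depending only on $d$ and $\mu$, such that*

$$H(w)\ge aP(w)\tag{3.1}$$

*for all $w$, $U\ge U_0$, $\beta\ge\beta_1$ and $M\ge M_0$. If $\mu\le1/4$, one may take $U_0\le C\sqrt\mu$.*

*Proof.* Let $Q$ be the multiplication by $w$ and $\Pi=I-Q$. Write $P=P(w)$. Momenta range over $(2\pi/M)\mathbb T$.

*Step 1: the Fermi sea is not invariant under shifts.* We claim that there are $\delta,\sigma>0$ with the following property for large $M$. For every $q$ with $\varepsilon(q)\ge1$, a fraction at least $\sigma$ of the momenta $k$ satisfy

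$$\varepsilon(k)\le\mu-2\delta,\qquad\varepsilon(k+q)\ge\mu+2\delta.\tag{3.2}$$

By continuity and compactness, it suffices to find, for each nonzero $q\in(\mathbb R/2\pi\mathbb Z)^d$, some $k$ with $\varepsilon(k)<\mu<\varepsilon(k+q)$. If there is none, the set $\Sigma=\{\varepsilon<\mu\}$ is invariant under the shift by $q$, up to a null set. Now

$$\int_\Sigma e^{ik_j}\,dk=\frac1{2d}\int_\Sigma(2d-\varepsilon)\,dk>0,$$

because $2d-\varepsilon$ has mean zero and $\Sigma$ is a nontrivial sublevel set of $\varepsilon$. Invariance forces $e^{iq_j}=1$ for every $j$, a contradiction.

Let $\varrho$ be an upper bound, valid for large $M$, on the fraction of momenta with $\varepsilon(k)<2\mu$. When $\mu\le1/4$, the subadditivity of $\sqrt\varepsilon$ shows that $\varepsilon(k)\le\mu/2$ and $\varepsilon(q)\ge1$ imply $\varepsilon(k+q)\ge3\mu/2$. In that case we may take

$$\delta=\mu/4,\qquad\sigma=c\mu^{d/2},\qquad\varrho=C\mu^{d/2}.\tag{3.3}$$

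Let $u$ be the unitary Fourier transform of $1-w$. Then $\sum_q\varepsilon(q)|u(q)|^2=P$. Since $|(Tw)(x)|$ is the number of broken edges at $x$, we also have

$$\sum_q\varepsilon(q)^2|u(q)|^2=\sum_x(Tw)(x)^2\ge2P.$$

The momenta with $\varepsilon(q)<1$ contribute at most $P$ to this sum. Hence $\sum_{\varepsilon(q)\ge1}|u(q)|^2\ge P/(16d^2)$.

Let $E_-$ and $E_+$ be the spectral projections on $T\le\mu-2\delta$ and $T\ge\mu+2\delta$. The entry of $\Pi$ between the plane waves $k$ and $k+q$ has modulus $|\mathbb T|^{-1/2}|u(q)|$. So (3.2) gives

$$\|E_+\Pi E_-\|^2\ge\sigma P/(16d^2).\tag{3.4}$$

*Step 2: zero temperature.* Let $H_{\mu'}$ be defined like $H$, with chemical potential $\mu'$ and with $F(\xi)$ replaced by $\min(\xi,0)$. Suppose that $|\mu'-\mu|\le\delta$, so that $\mu'\le2\mu$, and that $U>2\mu$. Put $G=(\mu'-T)_+$ and $J=(T-\mu')_+$. Let $K$ be the negative spectral projection of $J-G+UQ$. Then

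$$\begin{aligned}H_{\mu'}(w)&=\operatorname{Tr}\big((J-G+UQ)K\big)+\operatorname{Tr}(\Pi G\Pi)\\&=\|J^{1/2}K\|^2+\|(I-K)\Pi G^{1/2}\|^2+\operatorname{Tr}\big(Q(U-G)QK\big)-2\operatorname{Tr}(KQG\Pi).\end{aligned}$$

We have $J\ge\delta E_+$, $G\ge\delta E_-$ and

$$\|E_+\Pi E_-\|\le\|E_+K\|+\|(I-K)\Pi E_-\|.$$

The first two terms therefore add up to at least $\frac\delta2\|E_+\Pi E_-\|^2$. The last two add up to at least

$$(U-2\mu)\|KQ\|^2-2\|KQ\|\,\|QG\Pi\|\ \ge\ -\frac{\|QG\Pi\|^2}{U-2\mu}.$$

Write $G(y)=G(0,y)$, with $|y_j|\le M/2$. By translating a fixed path from $0$ to $y$, we see that $w(x)\ne w(x+y)$ for at most $|y|_1P$ sites $x$. Thus

$$\|QG\Pi\|^2\le P\sum_y|y|_1G(y)^2 .$$

The symbol $(\mu'-\varepsilon)_+$ of $G$ is at most $\mu'$. It is $2\sqrt{\mu'}$-Lipschitz in each variable and is nonzero on a fraction at most $\varrho$ of the momenta. Parseval's identity and the bound $|y_j|\le\frac M4|e^{2\pi iy_j/M}-1|$ give

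$$\sum_yG(y)^2\le\mu'^2\varrho,\qquad\sum_yy_j^2G(y)^2\le2\pi^2\mu'\varrho .$$

By the Cauchy–Schwarz inequality, $\|QG\Pi\|^2\le13\,d\mu^{3/2}\varrho P$. Now set

$$a=\frac{\delta\sigma}{128d^2},\qquad U_0=2\mu+\frac{13\,d\mu^{3/2}\varrho}{2a}.$$

For $U\ge U_0$, (3.4) yields $H_{\mu'}(w)\ge2aP$. Under (3.3) we have $U_0\le C\sqrt\mu$.

*Step 3: positive temperature.* For every real $\mu'$ we have $H_{\mu'}(w)\ge-2P$. Indeed, take $A_w$ at chemical potential $\mu'$. It differs from $\Pi A_0\Pi+QA_1Q$ by a matrix of trace norm at most $2P$. Moreover, for every kernel $K$,

$$\operatorname{Tr}(\Pi A_0\Pi K)\ge\operatorname{Tr}(\Pi\min(A_0,0)\Pi),$$

and the same holds for $Q$ and $A_1$.

Finally, $F(\xi)=\mathrm E\min(\xi-\zeta,0)$, where $\zeta$ is a logistic variable with $\mathrm P(\zeta>\xi)=(1+e^{\beta\xi})^{-1}$. Therefore

$$H(w)=\mathrm E\,H_{\mu+\zeta}(w)\ge\big(2a(1-2e^{-\beta\delta})-4e^{-\beta\delta}\big)P,$$

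which gives (3.1) for large $\beta$. ∎

### 3.2. DPP approximation

A two-sided surface bound is not enough for a Peierls argument. Its two constants differ, so the uncertainty due to all the other contours can exceed the cost of the one being removed. We need a local comparison, and the DPP substitution provides it. The proof combines Proposition 2.1 with the IMS localization formula (see Simon, 1983) and Jensen's trace inequality (see Hansen and Pedersen, 2003).

**Proposition 3.2.** *Let $\chi_0,\dots,\chi_n\ge0$ satisfy $\sum_j\chi_j^2=1$. For $1\le j\le n$, let $v_j$ be a configuration equal to $w$ on the support of $\chi_j$. Then*

$$H(w)\le\sum_{j=1}^ne(\chi_j^2,v_j)+\sum_{j=0}^n\mathcal E(\chi_j)+2P(w;\operatorname{supp}\chi_0).\tag{3.5}$$

*Proof.* Suppose first that $\chi_0=0$. Put $K_j=K_{v_j}$ and

$$K=\sum_j\chi_jK_j\chi_j.$$

Then $0\le K\le I$, so $K$ is the kernel of a DPP.

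Let $\psi$ be a unit eigenvector of $K$. The spectral measures of the $K_j$ in the vectors $\chi_j\psi$ add up to a probability measure whose mean is the eigenvalue of $\psi$. Apply Jensen's inequality and sum over an eigenbasis. This gives

$$\operatorname{Tr}\operatorname{ent}(K)\ge\sum_j\operatorname{Tr}\big(\chi_j^2\operatorname{ent}(K_j)\big).$$

Next, $\chi_jA_w\chi_j=\chi_jA_{v_j}\chi_j$. Using $2bb'=b^2+b'^2-(b-b')^2$, we get

$$\operatorname{Tr}(A_w\chi_jK_j\chi_j)=\operatorname{Tr}(\chi_j^2A_{v_j}K_j)+\sum_{\text{edges }\{x,y\}}(\chi_j(x)-\chi_j(y))^2K_j(x,y).$$

The last sum is at most $\mathcal E(\chi_j)$. By Proposition 2.1,

$$\operatorname{Tr}F(A_w)\le\sum_j\operatorname{Tr}\big(\chi_j^2F(A_{v_j})\big)+\sum_j\mathcal E(\chi_j).$$

Subtracting $\sum_xf_{w(x)}$ proves (3.5) in this case.

In general, split $\chi_0$ into $\chi_0(1-w)$ and $\chi_0w$. Attach to these two functions the constant configurations $0$ and $1$, whose local energies vanish. It remains to note that

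$$\mathcal E(\chi_0(1-w))+\mathcal E(\chi_0w)=\mathcal E(\chi_0)+2\sum_{\text{broken }\{x,y\}}\chi_0(x)\chi_0(y).\qquad∎$$

From now on we use only four properties of the local energies: translation covariance, vanishing on constant configurations, (3.1) and (3.5). In particular $H\ge0$.

The next lemma says that the energy is almost additive across a thick layer. Fix an integer $\ell\ge5$ and a function $D:\mathbb T\to\mathbb Z$ that changes by at most one along each edge. Put

$$V=\{D>0\},\qquad S_+=\{0<D\le\ell^2\},\qquad S_-=\{-\ell^2<D\le0\},\qquad S=S_+\cup S_- .$$

Define the cutoffs

$$\chi_+=\theta(D),\qquad\chi_-=\theta(1-D),\qquad\theta(r)=\sin\Big(\frac\pi2\min\{1,\max(r,0)/\ell^2\}\Big).$$

**Lemma 3.3.** *For every $w$ and $t\in\{0,1\}$, let $R=\ell^{-4}|S|+P(w^t_{S_+})+P(w^t_{S_-})$. Then*

$$H(w_V^t)\le e(\chi_+^2,w)+CR,\tag{3.6}$$

$$\big|H(w)-H(w_V^t)-H(w^t_{V^c})\big|\le CR.\tag{3.7}$$

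*Proof.* Let $\chi_0=(1-\chi_+^2-\chi_-^2)^{1/2}$, which is supported in $S$. Let $\varphi$ be any of $\chi_+,\chi_-,\chi_0$, or the complement $(1-\chi^2)^{1/2}$ of one of them. Then $\varphi$ changes by at most $\pi/(2\ell^2)$ along an edge, and only along edges that meet $S$. So $\mathcal E(\varphi)\le C\ell^{-4}|S|$. Note also that $P(w;S)\le P(w_S^t)\le R$.

Apply (3.5) to $w_V^t$, with the configuration $w$ attached to $\chi_+$ and nothing attached to its complement. On the support of that complement, $w_V^t=w^t_{S_+}$. This gives (3.6). By symmetry, $H(w^t_{V^c})\le e(\chi_-^2,w)+CR$.

If two configurations $v,v'$ agree on the support of $\varphi$, then (3.5) and $H(v')\ge0$ give

$$e(\varphi^2,v)\ge-C\ell^{-4}|S|-2P(v').\tag{3.8}$$

Taking $\varphi=\chi_0$, $v=w$ and $v'=w_S^t$, we obtain

$$H(w)=e(\chi_+^2,w)+e(\chi_-^2,w)+e(\chi_0^2,w)\ge H(w_V^t)+H(w^t_{V^c})-CR.$$

In the other direction, (3.5) gives

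$$H(w)\le e(\chi_+^2,w_V^t)+e(\chi_-^2,w^t_{V^c})+CR.$$

Use (3.8) with $\varphi^2=1-\chi_+^2$, $v=w_V^t$ and $v'=w^t_{S_+}$. It shows that $e(\chi_+^2,w_V^t)\le H(w_V^t)+CR$. The second term is bounded in the same way. ∎

## 4. Phase coexistence

We follow the plan of Zahradník (1984), comparing the partition functions of the two phases by induction on the volume. No cluster expansion is available, so the comparison is obtained from entropy inequalities and Lemma 3.3.

### 4.1. Constrained pressures

The parameters are chosen in the following order. First $\ell$ is large, depending on $d$ and $a$. Then $\eta\le\ell^{-4}$ is given. Next $\beta\ge\ell^4$ is large, depending on $d$, $a$ and $\eta$. Finally $M\to\infty$ along multiples of $L$, where

$$L=\ell^3,\qquad\kappa=L^d\ell^{-4}=L^{d-1}/\ell .$$

Note that $L^d\le\beta\kappa$.

Partition $\mathbb T$ into cubes of side $L$, called *blocks*. Adjacency of blocks is understood as in (F3). For a union of blocks $V$, let $\#V$ be its number of blocks. Let $V^+$ be $V$ together with the adjacent blocks, and put $b(V)=\#(V^+\setminus V)$.

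For a law $\nu$ on configurations, with entropy $\operatorname{Ent}(\nu)$, define

$$\Phi_V(\nu)=\operatorname{Ent}(\nu)+\mathrm E_\nu\Big(-\beta H(w)+h\sum_{x\in V}w(x)\Big).$$

Let $Z_t(V)$ be the sum of $\exp(-\beta H(w)+h\sum_{x\in V}w(x))$ over the configurations equal to $t$ outside $V$. If $\nu$ is carried by these configurations, then $\Phi_V(\nu)\le\log Z_t(V)$. Equality holds for the associated Gibbs law, which we denote by $\mathrm P_V^t$.

Call $\nu$ *$t$-admissible* if $\mathrm E_\nu|\{x:w(x)\ne t\}|\le\eta|\mathbb T|$. The constrained pressures are

$$\bar p_t(h)=|\mathbb T|^{-1}\max\{\Phi_{\mathbb T}(\nu):\nu\text{ is }t\text{-admissible}\}.$$

They are continuous in $h$. Since $H\ge0$ and $H$ vanishes on constant configurations,

$$\bar p_0(1)\le\log2+\eta<1\le\bar p_1(1),\qquad\bar p_1(-1)\le\log2-1+\eta<0\le\bar p_0(-1).$$

We can therefore fix $h=h_M\in[-1,1]$ such that

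$$\bar p_0(h)=\bar p_1(h)=:\bar p\in[0,2].$$

By concavity of the entropy, the two maxima are attained at translation-invariant laws $\nu_0$ and $\nu_1$.

**Lemma 4.1.** *Let $V$ be a union of blocks and $t\in\{0,1\}$.*

*(a) Let $V'$ be a union of blocks disjoint from $V^+$. If $w=t$ outside $V\cup V'$, then*

$$H(w)\le H(w_V^t)+H(w^t_{V'})+C\kappa\,b(V).$$

*(b) Let $w$ have law $\nu_t$, and let $\nu$ be the law of $w_V^t$. Then*

$$\log Z_t(V)\ge\Phi_V(\nu)\ge\bar p\,|V|-C\beta\kappa\,b(V).$$

*Proof.* Both claims are trivial if $V$ is empty or equal to $\mathbb T$.

For (a), apply (3.7) with $D=\ell^2+1-\operatorname{dist}(\cdot,V)$. The layer $S$ lies in $V^+\setminus V$, where $w=t$. Hence $R\le\kappa\,b(V)$.

For (b), let $D=\operatorname{dist}(\cdot,V^c)$ on $V$ and $D=1-\operatorname{dist}(\cdot,V)$ elsewhere. Then $|S|\le CL^db(V)$. By translation invariance, each site differs from $t$ with probability at most $\eta\le\ell^{-4}$. Hence $\mathrm ER\le C\kappa\,b(V)$. Also,

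$$\mathrm E\,e(\chi_+^2,w)=\frac{\mathrm EH(w)}{|\mathbb T|}\sum_x\chi_+(x)^2\le\frac{|V|}{|\mathbb T|}\,\mathrm EH(w).$$

Now (3.6) bounds the energy term of $\Phi_V(\nu)$ and (F1) bounds its entropy. The term in $h$ is exactly proportional to $|V|$. ∎

### 4.2. Contours

We now prove the upper bound that matches Lemma 4.1(b). Fix a cube $W\subset\mathbb T$ with $M/L-10$ blocks per side, and regard it as a subset of $\mathbb Z^d$. A union of blocks $V\subset W$ is *simple* if the blocks of $\mathbb Z^d$ outside $V$ form a connected set.

**Proposition 4.2.** *There is $C_1=C_1(d)$ such that, for every simple $V$ and $t\in\{0,1\}$,*

$$\log Z_t(V)\le\bar p\,|V|+C_1\beta\kappa\,b(V).\tag{4.1}$$

*Proof.* We argue by induction on $\#V$, for both values of $t$ at once. The empty set is trivial. The constant $C_1$ is the one produced in Step 5, and it does not depend on the induction hypothesis or on $\ell$.

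Let $w$ have law $\mathrm P_V^t$. We extend $w$ from $W$ to $\mathbb Z^d$ by the value $t$. All the cuts below are made within three blocks of $W$, so they also make sense on $\mathbb T$.

*Step 1: definition of contours.* A block has *label* $s\in\{0,1\}$ if it contains at most $L^d/\ell$ sites with $w\ne s$ and at most $L^{d-1}$ broken edges. Other blocks have no label. The blocks outside $V$ have label $t$. A block is *regular* if it and all its neighbours have one and the same label. A *contour* is a connected component $\Gamma$ of the non-regular blocks.

Consider the cube of $3^d$ blocks centred at a non-regular block. Either one of these blocks has more than $L^{d-1}$ broken edges, or each of the two values occurs at more than $L^d/\ell$ sites of the cube. By (F2), in both cases the cube contains at least $(L^d/\ell)^{1-1/d}=\kappa\ell^{1/d}$ broken edges. Hence

$$P(w;\Gamma^+)\ge3^{-d}\ell^{1/d}\kappa\,\#\Gamma.\tag{4.2}$$

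In each component of the complement of $\Gamma$, the blocks adjacent to $\Gamma$ are regular, and by (F3) they are connected. They therefore share a label, which we call the label of the component. Every block of the component that lies in $\Gamma^{++}$ has this label.

If a block does not have label $t$, it is contained in or surrounded by a contour whose unbounded complementary component has label $t$. To see this, remove the unbounded cluster of regular blocks and take the component of what remains that contains the given block. Its blocks adjacent to the cluster are non-regular and, by (F3), connected. The contour containing them has the required property.

Fix such a contour $\Gamma$. Let $Y_s$ be the union of the complementary components with label $s$, and put

$$I=Y_{1-t},\qquad O=V\cap Y_t .$$

We have $I\subset V$. Otherwise a path of blocks outside $V$, all labelled $t$, would lead from $I$ to infinity, whereas its last block in $I$ has label $1-t$. The set $I$ is simple. It is strictly smaller than $V$, because the blocks of $\Gamma$ adjacent to $I$ have label $1-t$ and so lie in $V$. Finally, $b(I)\le\#\Gamma$ and $O\cap I^+=\emptyset$.

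*Step 2: cutting out a contour.* We choose the position of the cut by averaging, as in De Giorgi's slicing method. For an integer $u\in[L/4,3L/4]$ and $s\in\{0,1\}$, let

$$D_s=\min\{\operatorname{dist}(\cdot,\Gamma^+),L\}-u\ \text{ on }Y_s,\qquad D_s=-u\ \text{ elsewhere}.$$

Let $V_s=\{D_s>0\}$. Let $R_s(u)$ be the error in Lemma 3.3 for the function $D_s$ and the value $s$.

The layers $S_\pm$ lie in $Y_s\cap(\Gamma^{++}\setminus\Gamma^+)$. This region has at most $5^d\#\Gamma$ blocks, all with label $s$. It thus contains at most $CL^{d-1}\#\Gamma$ broken edges, counting those between blocks, and at most $CL^d\#\Gamma/\ell$ sites with $w\ne s$.

A broken edge of $w^s_{S_\pm}$ is of one of two kinds.

* It is a broken edge of $w$ inside $S_\pm$. A given edge is of this kind for at most $\ell^2$ values of $u$.
* It joins a site of $S_\pm$ with $w\ne s$ to a site outside $S_\pm$. A given edge is of this kind for at most two values of $u$.

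There are at least $L/3$ values of $u$. One of them therefore satisfies

$$R_0(u)+R_1(u)\le C\Big(\ell^{-4}L^d+\frac{\ell^2L^{d-1}+L^d/\ell}{L}\Big)\#\Gamma\le C\kappa\,\#\Gamma .$$

For this $u$, put $v=w^t_{V_t}$ and $v'=w^{1-t}_{V_{1-t}}$. Apply (3.7) to $w$ with $D_t$, and then to $w^t_{V_t^c}$ with $D_{1-t}$. This gives

$$H(w)\ge H(v)+H(v')+H(v'')-C\kappa\,\#\Gamma,$$

where $v''$ agrees with $w$ on $\Gamma^+$. By (3.1) and (4.2),

$$H(w)\ge H(v)+H(v')+(3^{-d}a\ell^{1/d}-C)\,\kappa\,\#\Gamma.\tag{4.3}$$

*Step 3: the Peierls bound.* The configuration $v$ equals $t$ outside $O$, and $v'$ equals $1-t$ outside $I$. Together they determine $w$ outside $\Gamma^{++}$, a set of at most $5^dL^d\#\Gamma$ sites. Recall that $|h|\le1$ and $L^d\le\beta\kappa$. By (4.3), the probability that $\Gamma$ occurs with the given set $I$ is at most

$$\exp\big\{-(3^{-d}a\ell^{1/d}-C)\,\beta\kappa\,\#\Gamma\big\}\ \frac{Z_t(O)\,Z_{1-t}(I)}{Z_t(V)} .$$

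Lemma 4.1(a) gives

$$Z_t(V)\ge Z_t(O)Z_t(I)\,e^{-C\beta\kappa\#\Gamma}.$$

The induction hypothesis and Lemma 4.1(b) give

$$Z_{1-t}(I)\le Z_t(I)\,e^{(C_1+C)\beta\kappa\#\Gamma}.$$

This is where the equality $\bar p_0=\bar p_1$ is used.

We now fix $\ell$ so large that the resulting probability is at most $e^{-\beta\kappa\#\Gamma}$. Given $\Gamma$, there are at most $2^{3^d\#\Gamma}$ possible sets $I$. By (F3), a given block fails to have label $t$ with probability at most

$$\sum_{k\ge1}C^ke^{-\beta\kappa k}\le\eta/2,$$

provided $\beta$ is large.

*Step 4: counting sites.* The constant configuration shows that $\log Z_t(V)\ge-|V|$. On the other hand,

$$\log Z_t(V)=\Phi_V(\mathrm P_V^t)\le2|V|-\beta a\,\mathrm EP(w).$$

Hence $\mathrm EP(w)\le3|V|/(\beta a)$.

By (F2), in a block with label $t$ the number of sites with $w\ne t$ is at most $L$ times the number of broken edges. With Step 3, this gives, for large $\beta$,

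$$\mathrm E|\{x:w(x)\ne t\}|\le\Big(\frac\eta2+\frac{3L}{\beta a}\Big)|V|\le\eta|V|.\tag{4.4}$$

*Step 5: filling the complement.* Let $V'=\mathbb T\setminus V^+$, so that $b(V')\le b(V)$. Form a configuration that equals $w$ on $V$, equals $t$ on $V^+\setminus V$, and equals an independent sample of $\nu_t$ on $V'$.

By (4.4), its law is $t$-admissible. The entropies of the two parts add up. By both parts of Lemma 4.1,

$$\bar p\,|\mathbb T|\ge\log Z_t(V)+\bar p\,|V'|-C\beta\kappa\,b(V).$$

Since $\bar p\,|V^+\setminus V|\le2L^db(V)\le2\beta\kappa\,b(V)$, this proves (4.1) with a constant that depends only on $d$. ∎

### 4.3. Main results

**Theorem 4.3.** *Let $d\ge2$, $0<\mu<4d$ and $0<\eta<1/2$. Let $U_0(\mu)$ be as in Proposition 3.1. There is $\beta_0=\beta_0(d,\mu,\eta)$ with the following property. For all $U\ge U_0(\mu)$ and $\beta\ge\beta_0$, there is an activity $z_c$ such that*

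$$\lambda_-(z_c)\le\eta,\qquad\lambda_+(z_c)\ge1-\eta .$$

*In particular the pressure of the Falicov–Kimball model is not differentiable at $z_c$. For any given $U>0$, the hypothesis holds for all sufficiently small $\mu>0$.*

*Proof.* We may decrease $\eta$ so that $\eta\le\ell^{-4}$. Let $Z(h)=\sum_we^{-\beta H(w)+h|w|}$. Apply (3.7) to the cube $W$, with the function $D$ used in Lemma 4.1(b). It gives $H(w)\ge H(w_W^t)-O(M^{d-1})$. Here and below, the implied constants do not depend on $M$.

Only $O(M^{d-1})$ sites lie outside $W$. By Proposition 4.2,

$$\log Z(h_M)\le\log Z_t(W)+O(M^{d-1})\le\bar p\,|\mathbb T|+O(M^{d-1}).$$

Since $\Phi_{\mathbb T}(\nu_t)=\bar p\,|\mathbb T|$, for every real $r$ we have

$$\log Z(h_M+r)\ge\Phi_{\mathbb T}(\nu_t)+r\,\mathrm E_{\nu_t}|w|\ge\log Z(h_M)+r\,\mathrm E_{\nu_t}|w|-O(M^{d-1}).$$

Let $z_M$ correspond to $h_M$ through (2.1). The sequence $\log z_M$ is bounded. Along a subsequence, $z_M\to z_c$ and $\mathrm E_{\nu_t}|w|/|\mathbb T|\to\lambda_t$, where $|\lambda_t-t|\le\eta$.

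The finite-volume pressures are 1-Lipschitz in $\log z$, so we may pass to the limit:

$$p(z_ce^r)\ge p(z_c)+r\lambda_t\qquad(r\in\mathbb R,\ t\in\{0,1\}).$$

Thus $\lambda_-(z_c)\le\lambda_0\le\eta$ and $\lambda_+(z_c)\ge\lambda_1\ge1-\eta$. The last assertion follows from $U_0(\mu)\le C\sqrt\mu$. ∎

By Legendre duality, the free energy at fixed ion density is affine on $[\eta,1-\eta]$. This is the thermodynamic form of segregation.

The electron density jumps as well. By interlacing, changing $w$ at one site changes $\operatorname{Tr}K_w$ by at most one. Under $\nu_0$ and $\nu_1$, the electron density is therefore within $\eta$ of that of a free Fermi gas with chemical potential $\mu$ and $\mu-U$ respectively. At low temperature the second density is close to zero. The first takes any prescribed value in $(0,1)$ for a suitable $\mu$.

Our second application concerns ferromagnetism carried by conduction electrons, a mechanism proposed by Zener (1951). In the Kondo lattice with Ising spins, the local spins $1-2w(x)$ are coupled to the electron spin with strength $U/2$. Electrons with spin up see $A_w$ and those with spin down see $A_{1-w}$. In a magnetic field $h$, the local spins have density

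$$f(w)\propto e^{h|w|}\det(I+e^{-\beta A_w})\det(I+e^{-\beta A_{1-w}}).$$

**Corollary 4.4.** *Under the hypotheses of Theorem 4.3, the spontaneous magnetization of this model is at least $1-2\eta$.*

*Proof.* The local energies $\frac12(e_x(w)+e_x(1-w))$ are translation covariant, vanish on constant configurations, and satisfy (3.1) and (3.5). The model is their Gibbs law at inverse temperature $2\beta$.

The proof of Theorem 4.3 therefore gives a field $h_c$ at which the intensity jumps from at most $\eta$ to at least $1-\eta$. By the symmetry $w\mapsto1-w$, the value $1/2$ is a subgradient of the pressure at $h=0$. Convexity then forces $h_c=0$. ∎

The method gives no decay of correlations within the two phases. It also uses the fact that the ions are classical. The analogous question for the asymmetric Hubbard model, whose ground states were studied by Ueltschi (2004), is not settled here.
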